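\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\tA}{\mathsf{A}}
\newcommand{\tB}{\mathsf{B}}
\newcommand{\tC}{\mathsf{C}}
\newcommand{\tD}{\mathsf{D}}
\newcommand{\cont}{\mathrm{cont}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tot}{Tot}

\title[Rigidity beyond the stable range]{Homology of $p$-adic and real groups made discrete, beyond the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

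\begin{document}

\begin{abstract}
Let $G$ be a split simple group of classical type and of rank $r$ over a local field $k$ of characteristic zero.
For $p$-adic $k$, we prove that the abstract and the continuous cohomology of every compact open subgroup of $G(k)$, with finite coefficients, agree in degrees below $7r/4$.
For $k=\bb{R}$ or $\bb{C}$, we prove Milnor's isomorphism conjecture in the same range.
Both results follow from a vanishing theorem for the homology of congruence subgroups over henselian valuation rings.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{}
How much does the homology of a topological group change when we forget the topology?
Let $\Gamma$ be a Lie group and $\Gamma^\delta$ its underlying discrete group.
Milnor \cite{Mi83} conjectured that
\begin{equation}\label{eq:milnor}
	H_i(\mathrm{B}\Gamma^\delta;\bb{F}_\ell)\to H_i(\mathrm{B}\Gamma;\bb{F}_\ell)
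\end{equation}
is bijective for all $i$ and all primes $\ell$, and he proved this for solvable groups.
Suslin \cite{Su84} proved it for $\GL_n(\bb{R})$ and $\GL_n(\bb{C})$ in the stable range $i\le n$.
Over $\bb{C}$, the following theorem extends the range to $3i<5n+2$.

\begin{theorem}[Galatius--Kupers--Randal-Williams \cite{GKR}]
If $k$ is an algebraically closed field, then $H_i(\GL_n(k),\GL_{n-1}(k);\bb{F}_\ell)=0$ for $i<5n/3$.
\end{theorem}

There is a parallel problem for a profinite group $\Gamma$ and a finite discrete $\Gamma$-module $M$.
It concerns the map
\begin{equation}\label{eq:mislin}
	H^i_\cont(\Gamma;M)\to H^i(\Gamma^\delta;M).
\end{equation}
Mislin asked when this is bijective for a pro-$p$ group and $M=\bb{F}_p$, see \cite[Question 1]{FKRS}.
He showed that it is always bijective for groups which are poly-$\bb{Z}_p$ by finite.
For free pro-$p$ groups it fails in degree two \cite{IM18}.
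For $p$-adic analytic groups with a semisimple part, the literature on the question has concentrated on degree two.

\begin{theorem}[Sury \cite{Sur93}, cf.\ {\cite[\S1]{FKRS}}]
For a $p$-adic analytic pro-$p$ group of Chevalley type and $M=\bb{F}_p$, the map \eqref{eq:mislin} is bijective for $i=2$.
\end{theorem}

See \cite{Kl16} for later work in that degree.
We treat both problems in a range which grows with the rank and passes the stable range.
By a \textit{split classical group} we mean a split almost simple algebraic group $G$ of type $\tA_r$ $(r\ge1)$, $\tB_r$, $\tC_r$ $(r\ge2)$ or $\tD_r$ $(r\ge4)$.
Let $d(G)$ be the largest integer $d$ with
\[
	4d<\begin{cases} 7r+10 &\text{in type }\tA_r,\\ 7r+3 &\text{in types }\tB_r,\tC_r,\\ 7r &\text{in type }\tD_r.\end{cases}
\]
For instance, $d(\SL_n)=\lfloor(7n+2)/4\rfloor$.
Here is the main result.

\begin{theorem}\label{main}
Let $\Gamma$ be a compact $p$-adic analytic group.
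Suppose that the quotient of $\Lie\Gamma$ by its radical is $\bigoplus_j\Lie G_j$, where $G_j$ is a split classical group over a finite extension $k_j$ of $\bb{Q}_p$.
Let $d$ be an integer with $d\le d(G_j)$ for all $j$.
Then, for every finite discrete $\Gamma$-module $M$, the map \eqref{eq:mislin} is bijective for $i\le d$ and injective for $i=d+1$.
\end{theorem}

For example, let $p$ be odd and let $\Gamma$ be the kernel of $\SL_n(\bb{Z}_p)\to\SL_n(\bb{F}_p)$.
By Lazard's computation of the continuous cohomology \cite{La65}, we get
\[
	H^i(\Gamma^\delta;\bb{F}_p)\simeq{\textstyle\bigwedge^i}\,\mathfrak{sl}_n(\bb{F}_p)^\vee\qquad\text{for }i\le(7n+2)/4.
\]

\begin{theorem}\label{main2}
Let $G$ be a split classical group over $k=\bb{R}$ or $\bb{C}$, and let $\Gamma$ be a Lie group with the same Lie algebra as $G(k)$.
Then \eqref{eq:milnor} is bijective for all $i\le d(G)$ and all primes $\ell$.
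\end{theorem}

This raises the slope $5/3$ of \cite{GKR} to $7/4$, and it applies also to $\SL_n(\bb{R})$ and to spin groups.
For the full orthogonal groups over $\bb{C}$ and for the symplectic groups, stability theorems with longer ranges are available \cite{Sa86,Sc21}, so the main interest of Theorem \ref{main2} is in types $\tA$ and $\tD$.
We do not settle either problem in all degrees, and we do not treat non-split or exceptional groups.

The two theorems are deduced from an unstable form of the rigidity theorem in $K$-theory.

\begin{theorem}\label{main3}
Let $G$ be a split classical group over a field $k$ of characteristic zero.
Let $V\supset k$ be a henselian valuation ring whose maximal ideal $\m$ satisfies $V=k\oplus\m$ and $\m=\m^2\ne0$.
Then, for every prime $\ell$,
\[
	H_i\bigl(\ker(G(V)\to G(k));\bb{F}_\ell\bigr)=0\qquad\text{for }1\le i\le d(G).
\]
\end{theorem}

\subsection{Outline}
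In \S\ref{congruence}, we derive the stable case of Theorem \ref{main3} from the rigidity theorems of Gabber and Karoubi.

In \S\ref{building}, the congruence subgroup acts on the part of the Tits building which is congruent to one chamber.
Complexes of frames congruent to the standard frame were used by Suslin \cite{Su96} and Iwasa \cite{Iw16} to prove homology stability for $\GL_n$ of Tor-unital $\bb{Q}$-algebras and of commutative Tor-unital pro rings, in degrees up to about $n/2$.
The condition $\m=\m^2$ plays the role of Tor-unitality here.
We use two opposite chambers at once, which doubles the connectivity (Theorem \ref{thm:double}).
This is a counterpart, for congruence subgroups of any type, of the vanishing line of slope two which \cite{GKR} obtains from the tensor square of the Steinberg module.

In \S\ref{rigidity}, we prove Theorem \ref{main3} by an induction along Dynkin diagrams.
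The slopes $3/2$ and $5/3$ appear on the way, as they do in \cite{GKR}.
The step to $7/4$ uses the diagram $\tD_4$, even for groups of type $\tA$.
In \S\ref{local}, we take for $\m$ the infinitesimals in an ultrapower of a local field, and we prove Theorems \ref{main} and \ref{main2}.

\subsection{Notation}
\begin{enumerate}[1.]
\item We fix a prime $\ell$ and put $\Lambda=\bb{F}_\ell$.
Chains and homology have coefficients in $\Lambda$ unless others are indicated.
The homology of a group always means that of the abstract group, and $C_*(\Gamma)$ is the bar complex, with the symbols $[g_1|\dotsb|g_q]$ as a basis.
\item For a complex $M$ of $\Lambda$-vector spaces in non-negative degrees, we put
\[
	\nu(M)=\inf\{i\mid H_i(M)\ne0\}\in\bb{N}\cup\{\infty\}.
\]
Then $\nu(M\otimes N)=\nu(M)+\nu(N)$.
An exact sequence $0\to M'\to M\to M''\to0$ gives
\[
	\nu(M)\ge\min(\nu(M'),\nu(M'')),\qquad\nu(M'')\ge\min(\nu(M),\nu(M')+1).
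\]
\item Let $J_0\subset J_1$ be finite sets, and let $I\mapsto M_I$ be a covariant cube of complexes indexed by $J_0\subset I\subset J_1$.
Its total complex $\Tot_{J_0\subset I\subset J_1}M_I$ has $M_I$ shifted up by $|J_1\setminus I|$.
It is acyclic if, for some $s\in J_1\setminus J_0$, all the maps $M_I\to M_{I\cup\{s\}}$ are quasi-isomorphisms.
\item Algebraic groups are affine.
\end{enumerate}

\section{Congruence subgroups}\label{congruence}

\subsection{Definitions}
Until the end of \S\ref{rigidity}, $k$, $V$ and $\m$ are as in Theorem \ref{main3}, and $F$ is the fraction field of $V$.
For an algebraic group $H$ over $k$, we put
\[
	H(\m)=\ker(H(V)\to H(k)).
\]
This group depends only on the identity component of $H$.

\begin{lemma}\label{lem:hensel}
\leavevmode
\begin{enumerate}[(i)]
\item If $H_1,H_2\subset H$ are closed subgroups with $\Lie H_1+\Lie H_2=\Lie H$, then $H(\m)=H_1(\m)H_2(\m)$.
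\item If $H\to H'$ is surjective, then so is $H(\m)\to H'(\m)$.
The latter map is bijective if the kernel of the former is finite, and it is a homology isomorphism if that kernel is solvable.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f\colon X\to Y$ be a morphism of $k$-varieties which is smooth at $x\in X(k)$.
Since $V$ is henselian, a $V$-point of $Y$ reducing to $f(x)$ lifts to a $V$-point of $X$ reducing to $x$, uniquely if $f$ is \'etale at $x$.
As $k$ has characteristic zero, this gives everything except the last assertion.

If $N$ is commutative, its power maps are \'etale at $1$.
So $N(\m)$ is a $\bb{Q}$-vector space, and it has the $\Lambda$-homology of a point.
The Hochschild--Serre spectral sequence extends the last property to solvable $N$, and then yields the last assertion.
\end{proof}

\subsection{Stable acyclicity}
Let $\mathbf{G}_n$ be $\GL_n$, $\Sp_{2n}$, or the orthogonal group of the hyperbolic form of rank $2n$.
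Put $\mathbf{G}=\bigcup_n\mathbf{G}_n$.

\begin{theorem}[Gabber \cite{Ga92}, Karoubi \cite{Ka84}; see also \cite{La22}]\label{thm:gabber}
The map $H_*(\mathbf{G}(V))\to H_*(\mathbf{G}(k))$ is bijective.
\end{theorem}

The usual formulation is that, for a henselian local ring in which $2\ell$ is invertible, reduction to the residue field is an isomorphism on algebraic, symplectic and orthogonal $K$-theory with $\bb{Z}/\ell$-coefficients.
Thus the fiber of the split map of infinite loop spaces $\mathrm{B}\mathbf{G}(V)^+\to\mathrm{B}\mathbf{G}(k)^+$ has uniquely $\ell$-divisible homotopy groups, and the form stated above follows.

\begin{corollary}\label{cor:stable}
Let $G_n$ be one of the split groups $\SL_n$, $\SO_{2n+1}$, $\Sp_{2n}$, $\SO_{2n}$, with the standard inclusions.
Then $\varinjlim_nH_i(G_n(\m))=0$ for $i>0$.
\end{corollary}
\begin{proof}
We first check that $\mathbf{G}(k)$ acts trivially on $H_*(\mathbf{G}(\m))$.
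Let $g\in\mathbf{G}_n(k)$, and let $x$ be a class coming from $\mathbf{G}_n(\m)$.
Take $N>2n$.
In the identity component of $\mathbf{G}_N$, there are opposite parabolic subgroups $P^\pm$ whose common Levi subgroup $L$ is the identity component of $\mathbf{G}_{N-1}\times\GL_1$.
Conjugation by a $k$-point of the unipotent radical of $P^\pm$ preserves the projection $P^\pm(\m)\to L(\m)$, which is a homology isomorphism by Lemma \ref{lem:hensel}.
Hence such a point fixes $x$.
These points generate the commutator subgroup of $\mathbf{G}_N(k)$, which contains $g\oplus g^{-1}\oplus1$.
Since $1\oplus g^{-1}\oplus1$ centralizes $\mathbf{G}_n(\m)$, we get $gx=x$.

Suppose that $q>0$ is minimal with $H_q(\mathbf{G}(\m))\ne0$.
In the Hochschild--Serre spectral sequence of $\mathbf{G}(V)=\mathbf{G}(k)\ltimes\mathbf{G}(\m)$, no non-zero differential leaves the bottom row.
So $E^2_{0,q}=H_q(\mathbf{G}(\m))$ survives, contrary to Theorem \ref{thm:gabber}.

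This settles $\Sp_{2n}$ and $\SO_{2n}$.
It settles $\SL_n$ too, by Lemma \ref{lem:hensel} applied to the maps from $\SL_n$ and $\GL_n$ to $\mathrm{PGL}_n$.
Finally, a hyperbolic plane is $\langle1\rangle\perp\langle-1\rangle$, so the odd and the even split orthogonal groups form interleaved systems.
\end{proof}

\section{Connectivity of the double building}\label{building}

In this section, $G$ is any split semisimple group over $k$ of rank $r\ge1$.
Choose a split maximal torus and opposite Borel subgroups $B$, $B^-$ containing it.
Let $N^-$ be the unipotent radical of $B^-$, and $S$ the set of simple roots, regarded as a Dynkin diagram.
For $J\subset S$, let $P_J\supset B$ and $P_J^-\supset B^-$ be the corresponding opposite parabolic subgroups, and let $G_J$ be the derived group of their common Levi subgroup.
Thus $P_\emptyset=B$, $G_\emptyset=1$ and $P_S=G_S=G$.

\subsection{The building near a chamber}
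Let $\Delta$ be the Tits building of $G(F)$; we refer to \cite{AB08} for buildings.
Its simplices are the cosets $gP_J(F)$ with $J\ne S$, and such a simplex has dimension $r-1-|J|$.
We write $\gamma$ for the chamber $B(F)$ and $\Sigma$ for the standard apartment.
The chambers of $\Sigma$ are the $n_w\gamma$, where the $n_w\in G(k)$ represent the Weyl group.

The next lemma is the usual proof of the Solomon--Tits theorem.

\begin{lemma}\label{lem:shell}
Let $Y\subset\Delta$ be a non-empty finite union of apartments with a common chamber $\delta$.
Then $\tilde{H}_i(Y)=0$ for $i<r-1$.
\end{lemma}
\begin{proof}
List the chambers of $Y$ in order of non-decreasing distance from $\delta$.
Suppose that a chamber $\varepsilon$ shares a face $\tau$, possibly empty, with an earlier chamber.
Then $\varepsilon$ is not the projection of $\delta$ to $\tau$.
By the gate property, there is a minimal gallery from $\varepsilon$ to $\delta$ whose second chamber contains $\tau$.
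That chamber lies in $Y$, because apartments are convex, and it precedes $\varepsilon$.
So our list is a shelling of $Y$.
\end{proof}

Let $\Delta(\m)\subset\Delta$ be the union of the closed chambers $g\gamma$ with $g\in G(\m)$.
By Lemma \ref{lem:hensel}(i), its set of chambers is $N^-(\m)\gamma$.
It is a variant of the complex of chambers opposite to a given one, studied in \cite{Ab96}.

\begin{proposition}\label{prop:spherical}
$\tilde{H}_i(\Delta(\m))=0$ for $i<r-1$.
\end{proposition}
\begin{proof}
Let $\Omega=N^-B\simeq N^-\times B$ be the big cell.
It is an open neighborhood of $1$, and $1$ lies in the closure of $Bn_wB$.
Hence $\{b\in B\mid bn_w\in\Omega\}$ is open and non-empty for each $w$.
Since $B(k)$ is dense in $B$, we can fix $b\in B(k)$ with $bn_w\in\Omega(k)$ for all $w$.
The Borel subgroup $B'=bB^-b^{-1}$ is opposite to $B$, and it fixes a chamber $\delta$ of $b\Sigma$.

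Let $v\in N^-(\m)$.
By Lemma \ref{lem:hensel}(i), we have $v\gamma=g\gamma$ for some $g\in B'(\m)$.
The apartment $\Sigma_v=gb\Sigma$ contains both $v\gamma$ and $\delta$.
The element $gbn_w\in G(V)$ reduces to a point of $\Omega(k)$, so it lies in $\Omega(V)=N^-(V)B(V)$.
Therefore all chambers of $\Sigma_v$ belong to $N^-(V)\gamma$.

Now let $u_1,\dotsc,u_m\in N^-(\m)$.
Choose a cocharacter $\lambda$ of the torus which is positive on the negative roots.
Conjugation by $\lambda(t)$ multiplies the root coordinates of $N^-$ by powers $t^a$ with $1\le a\le h$, for some $h$.
Since $\m=\m^{h+1}$ and finitely generated ideals of $V$ are principal, there is $t\in\m\setminus\{0\}$ such that all coordinates of the $u_j$ lie in $t^h\m$.
Then
\[
	v_j:=\lambda(t)^{-1}u_j\lambda(t)\in N^-(\m),\qquad\lambda(t)N^-(V)\lambda(t)^{-1}\subset N^-(\m).
\]
As $\lambda(t)$ fixes $\gamma$, the apartment $\lambda(t)\Sigma_{v_j}$ lies in $\Delta(\m)$, and it contains $u_j\gamma$ and $\lambda(t)\delta$.
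Thus every finite subcomplex of $\Delta(\m)$ lies in a subcomplex $Y\subset\Delta(\m)$ to which Lemma \ref{lem:shell} applies.
\end{proof}

\subsection{Supports}\label{supports}
For $J\subset S$, put
\[
	C(J)=C_*(G_J(\m)),\qquad\tilde{C}(J)=C(J)/C(\emptyset).
\]
The complex $\tilde{C}(J)$ computes reduced homology.
We have $\Lie G_I\cap\Lie G_J=\Lie G_{I\cap J}$, and hence $G_I(\m)\cap G_J(\m)=G_{I\cap J}(\m)$.
So each symbol of $C(S)$ lies in $C(J)$ for a smallest $J$, which we call its \textit{support}.

\begin{definition}
For $E\subset J\subset S$, we put
\[
	R(J,E)=C(J)\Big/\sum_{s\in E}C(J\setminus\{s\}),\qquad Q(J)=R(J,J).
\]
\end{definition}

The symbols whose support lies between $E$ and $J$ form a basis of $R(J,E)$.
By Lemma \ref{lem:hensel}(ii), this complex depends only on the Dynkin diagram $J$ and its subset $E$.
We therefore also write $Q(\tA_r)$, $\tilde{C}(\tD_r)$, and so on.

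\begin{lemma}\label{lem:support}
\leavevmode
\begin{enumerate}[(i)]
\item For $s\in J\setminus E$, there is an exact sequence
\[
	0\to R(J\setminus\{s\},E)\to R(J,E)\to R(J,E\cup\{s\})\to0.
\]
\item If $J=J_1\sqcup J_2$ with no edge between $J_1$ and $J_2$, then $R(J,E)$ is quasi-isomorphic to $R(J_1,E\cap J_1)\otimes R(J_2,E\cap J_2)$.
\item The projection $\Tot_{J\setminus E\subset I\subset J}C(I)\to R(J,E)$ is a quasi-isomorphism.
If $E\ne\emptyset$, the same holds with $\tilde{C}(I)$ in place of $C(I)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is read off from the bases.
For (ii), we have $G_I(\m)=G_{I\cap J_1}(\m)\times G_{I\cap J_2}(\m)$ for all $I\subset J$, and we apply the Eilenberg--Zilber theorem for pairs.
For (iii), take homology in the direction of the cube first.
A symbol with support $I_0$ contributes the constant cube on $I_0\cup(J\setminus E)\subset I\subset J$, whose total complex is acyclic unless $E\subset I_0$.
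\end{proof}

\subsection{The connectivity theorem}

\begin{theorem}\label{thm:double}
For every split semisimple group of rank $r$, we have $\nu(Q(S))\ge2r$.
\end{theorem}
\begin{proof}
Write $\Gamma=G(\m)$, and consider the complexes of $\Gamma$-modules
\[
	K=\Tot_{J\subset S}\Lambda[\Gamma/P_J(\m)],\qquad K^-=\Tot_{I\subset S}\Lambda[\Gamma/P^-_I(\m)].
\]
Since $\Gamma\cap P_J(F)=P_J(\m)$, the complex $K$ is the augmented chain complex of $\Delta(\m)$, shifted up by one.
So $\nu(K)\ge r$ by Proposition \ref{prop:spherical}, and likewise $\nu(K^-)\ge r$.
It follows that
\begin{equation}\label{eq:double}
	H_i(\Gamma;K\otimes K^-)=0\qquad\text{for }i<2r.
\end{equation}

Both $G_J$ and $P_J$ map onto the adjoint group of $G_J$ with solvable kernel.
Hence $G_J(\m)\to P_J(\m)$ is a homology isomorphism.
By Shapiro's lemma and Lemma \ref{lem:support}(iii), we get $H_*(Q(S))\simeq H_*(\Gamma;K)$.

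The degree zero part of $K^-$ is $\Lambda$, so $K$ is a subcomplex of $K\otimes K^-$.
The quotient has a finite filtration whose graded pieces are shifts of the complexes $K\otimes\Lambda[\Gamma/P_I^-(\m)]$ with $I\ne S$.
In view of \eqref{eq:double} and Shapiro's lemma, it remains to prove that
\begin{equation}\label{eq:parabolic}
	H_*(P_I^-(\m);K)=0\qquad\text{for }I\ne S.
\end{equation}

By Lemma \ref{lem:hensel}(i), the group $P_I^-(\m)$ acts transitively on $\Gamma/P_J(\m)$.
The stabilizer of the base point is $(P_I^-\cap P_J)(\m)$.
The roots of $P_I^-\cap P_J$ are the positive roots in the span of $I$ and the negative roots in the span of $J$.
So this group has a Levi subgroup with derived group $G_{I\cap J}$.
As above, the inclusion $G_{I\cap J}(\m)\to(P_I^-\cap P_J)(\m)$ is a homology isomorphism.
These inclusions are natural in $J$, whence
\[
	H_*(P_I^-(\m);K)\simeq H_*\bigl(\Tot_{J\subset S}C(I\cap J)\bigr).
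\]
The last cube is constant in the direction of any $s\in S\setminus I$.
This proves \eqref{eq:parabolic}.
\end{proof}

\section{Unstable rigidity}\label{rigidity}

We now combine Theorem \ref{thm:double} with Corollary \ref{cor:stable}.

\subsection{The key lemma}
We consider the following sequences $S_0\subset S_1\subset\dotsb$ of Dynkin diagrams.
\begin{description}
\item[Family $\tA$] $S_n=\tA_{n+1}$, and $S_0$ is an end vertex.
\item[Families $\tB$ and $\tC$] $S_n=\tB_{n+1}$ or $\tC_{n+1}$, and $S_0$ is the unique short or long simple root, respectively.
\item[Family $\tD$] $S_n=\tD_{n+2}$, and $S_0$ consists of the two ends of the fork.
Here $\tD_2=\tA_1\sqcup\tA_1$ and $\tD_3=\tA_3$.
\end{description}
In each case $S_n=S_0\cup\{s_1,\dotsc,s_n\}$, where $s_1,\dotsc,s_n$ is a path of type $\tA_n$ and only $s_1$ is joined to $S_0$.
Put $M_n=R(S_n,S_0)$, so that $M_0\subset M_1\subset\dotsb$.

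The union of the $M_n$ is acyclic.
Indeed, for each $E\subset S_0$, the groups with diagrams $S_n\setminus E$ form, up to isogeny and renumbering, one of the systems of Corollary \ref{cor:stable}.
So $\varinjlim_n\tilde{C}(S_n\setminus E)$ is acyclic, and we apply Lemma \ref{lem:support}(iii).

For a real number $1\le\alpha\le2$, consider the condition
\begin{description}
\item[$(*)_\alpha$] $\nu(Q(\tA_a))\ge\alpha a+1$ for all $a\ge1$.
\end{description}

\begin{lemma}\label{lem:key}
Assume $(*)_\alpha$, and fix one of the four families.
Let $\beta$ be a real number such that $\nu(Q(S_n))\ge\alpha(n-1)+\beta+1$ for all $n\ge1$.
Then
\[
	\nu(M_n)\ge\alpha n+\beta\qquad\text{for all }n\ge0.
\]
\end{lemma}
\begin{proof}
Let $N\ge1$.
We have $M_N/M_{N-1}=R(S_N,S_0\cup\{s_N\})$.
Apply Lemma \ref{lem:support}(i) successively to $s_{N-1},s_{N-2},\dotsc,s_1$.
This gives a finite filtration of $M_N/M_{N-1}$ whose graded pieces are $Q(S_N)$ and
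\[
	R\bigl(S_N\setminus\{s_{N-a}\},\,S_0\cup\{s_{N-a+1},\dotsc,s_N\}\bigr),\qquad1\le a\le N-1.
\]
By Lemma \ref{lem:support}(ii), the displayed complex is quasi-isomorphic to $Q(\tA_a)\otimes M_{N-a-1}$.

We prove by induction on $d$ that $H_d(M_n)=0$ for all $n$ with $d<\alpha n+\beta$.
There is nothing to prove for $d<0$.
Fix $d\ge0$ and such an $n$, and let $N>n$.
Then $d+1<\alpha(N-1)+\beta+1$, so $H_{d+1}(Q(S_N))=0$.
Suppose that $i+j=d+1$ and $H_i(Q(\tA_a))\ne0$.
By $(*)_\alpha$,
\[
	j\le d-\alpha a<\alpha(N-a-1)+\beta.
\]
In particular $j<d$, and the induction hypothesis gives $H_j(M_{N-a-1})=0$.
We conclude that $H_{d+1}(M_N/M_{N-1})=0$ for all $N>n$.
Hence $H_d(M_n)$ injects into $\varinjlim_NH_d(M_N)=0$.
\end{proof}

We write $T_r=C(\tA_r)/C(\tA_{r-1})$ for the complex $M_{r-1}$ of the family $\tA$.
Note that $T_1=Q(\tA_1)=\tilde{C}(\tA_1)$.

\begin{corollary}\label{cor:key}
Assume $(*)_\alpha$. Then:
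\begin{enumerate}[(i)]
\item $\nu(T_r)\ge\alpha(r+1)$ and $\nu(\tilde{C}(\tA_r))\ge\alpha(r+2)-1$ for $r\ge1$.
\item $\nu(\tilde{C}(\tB_r))$ and $\nu(\tilde{C}(\tC_r))$ are at least $\alpha(r+1)-1$ for $r\ge2$.
\item $\nu(\tilde{C}(\tD_r))\ge\alpha r$ for $r\ge4$.
\end{enumerate}
\end{corollary}
\begin{proof}
(i) By $(*)_\alpha$, Lemma \ref{lem:key} applies to the family $\tA$ with $\beta=2\alpha$.
This is the first inequality.
If $d<\alpha(r+2)-1$, then $H_{d+1}(T_m)=0$ for all $m>r$.
So $H_d(\tilde{C}(\tA_r))$ injects into the stable group, which is zero by Corollary \ref{cor:stable}.

(ii) Theorem \ref{thm:double} gives $\nu(Q(S_n))\ge2n+2$, so we may take $\beta=3$.
Thus $\nu(M_{r-1})\ge\alpha(r-1)+3\ge\alpha(r+1)-1$.
Now use (i) and the exact sequence
\[
	0\to\tilde{C}(\tA_{r-1})\to\tilde{C}(S_{r-1})\to M_{r-1}\to0.
\]

(iii) Here $\nu(Q(S_n))\ge2n+4$, so we may take $\beta=5$.
Thus $\nu(M_{r-2})\ge\alpha(r-2)+5\ge\alpha r$.
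The kernel $Z$ of $\tilde{C}(\tD_r)\to M_{r-2}$ sits in an exact sequence
\[
	0\to\tilde{C}(\tA_{r-2})\to\tilde{C}(\tA_{r-1})\oplus\tilde{C}(\tA_{r-1})\to Z\to0.
\]
By (i), $\nu(Z)\ge\min(\alpha(r+1)-1,\alpha r)=\alpha r$.
\end{proof}

\subsection{Raising the slope}

\begin{proposition}\label{prop:slope}
The condition $(*)_{7/4}$ holds.
\end{proposition}
\begin{proof}
Theorem \ref{thm:double} gives $\nu(Q(\tA_a))\ge2a$.
So the inequality in $(*)_\alpha$ is automatic when $(2-\alpha)a\ge1$.
In particular $(*)_1$ holds, and we only have to improve the bound for $a=1,2,3$.
We use throughout that the finite values of $\nu$ are integers.

\medskip\noindent
\textit{Step 1: $(*)_1\Rightarrow(*)_{3/2}$.}
For $n\ge1$, we have $\nu(Q(\tA_{n+1}))\ge2n+2\ge n+3$.
So Lemma \ref{lem:key} applies to the family $\tA$ with $\alpha=1$ and $\beta=3$.
It gives $\nu(Q(\tA_1))=\nu(M_0)\ge3$, and $(*)_{3/2}$ follows.

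\medskip\noindent
\textit{Step 2: $(*)_{3/2}\Rightarrow(*)_{5/3}$.}
Corollary \ref{cor:key}(i) with $\alpha=3/2$ gives $\nu(T_2)\ge5$ and $\nu(T_1)=\nu(\tilde{C}(\tA_1))\ge4$.
The exact sequence $0\to T_1\to T_2\to Q(\tA_2)\to0$ now shows that
\begin{equation}\label{eq:low}
	\nu(Q(\tA_1))\ge4,\qquad\nu(Q(\tA_2))\ge5.
\end{equation}
This implies $(*)_{5/3}$.

\medskip\noindent
\textit{Step 3: $(*)_{5/3}\Rightarrow(*)_{7/4}$.}
Corollary \ref{cor:key} with $\alpha=5/3$ gives
\[
	\nu(\tilde{C}(\tA_2))\ge6,\qquad\nu(\tilde{C}(\tA_3))\ge8,\qquad\nu(\tilde{C}(\tD_4))\ge7.
\]
Let $E$ be the set of the three ends of $\tD_4$, and consider the exact sequence
\[
	0\to Q(E)\to R(\tD_4,E)\to Q(\tD_4)\to0.
\]
We have $\nu(Q(E))=3\nu(Q(\tA_1))\ge12$, and $\nu(Q(\tD_4))\ge8$ by Theorem \ref{thm:double}.
By Lemma \ref{lem:support}(iii), the complex
\[
	X=\Tot_{\tD_4\setminus E\subset I\subset\tD_4}\tilde{C}(I)
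\]
therefore satisfies $\nu(X)\ge8$.
Let $X'\subset X$ be the subcomplex formed by the terms with $I\ne\tD_4\setminus E$.
These are of types $\tD_4$, $\tA_3$ and $\tA_2$, shifted by $0$, $1$ and $2$ respectively.
So $\nu(X')\ge\min(7,8+1,6+2)=7$, and $\nu(X/X')\ge8$.
But $X/X'$ is $\tilde{C}(\tA_1)$ shifted by $3$.
We have proved that
\[
	\nu(\tilde{C}(\tA_1))\ge5.
\]

Let $E'$ be the set of the two ends of $\tA_3$.
Lemma \ref{lem:support}(iii) now gives
\[
	\nu(R(\tA_3,E'))\ge\min(8,6+1,5+2)=7.
\]
The complex $Q(\tA_3)$ is the quotient of $R(\tA_3,E')$ by $Q(E')$, and $\nu(Q(E'))\ge10$.
Hence $\nu(Q(\tA_3))\ge7$.
Together with \eqref{eq:low}, this gives $(*)_{7/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
By Proposition \ref{prop:slope} and Corollary \ref{cor:key}, the reduced homology of $G(\m)$ vanishes in degrees below $(7r+10)/4$ in type $\tA_r$, below $(7r+3)/4$ in types $\tB_r$ and $\tC_r$, and below $7r/4$ in type $\tD_r$.
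\end{proof}

\section{Groups over local fields}\label{local}

From now on, $k$ is $\bb{R}$, $\bb{C}$ or a finite extension of $\bb{Q}_p$, and $G$ is a split classical group over $k$.

\subsection{Pro acyclicity near the identity}
Fix a non-principal ultrafilter $\omega$ on $\bb{N}$.
In the ultrapower $k^\omega$, let $V$ consist of the classes of bounded sequences, and $\m$ of those with $\omega$-limit zero.
Then $V$ is a valuation ring with maximal ideal $\m\ne0$.
We have $V=k\oplus\m$, since $k$ is locally compact.
The ring $V$ is henselian, since a simple root of a polynomial over $k$ persists and varies continuously under small changes of the coefficients.
Finally $\m=\m^2$, since every $x\in k$ is a product of two elements of absolute value at most $c|x|^{1/2}$, where $c$ depends only on $k$.
So Theorem \ref{main3} applies.
The group $G(\m)$ consists of the classes of sequences in $G(k)$ with $\omega$-limit $1$.

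For a neighborhood $U$ of $1$ in $G(k)$, let $C_*(U)\subset C_*(G(k))$ be the subcomplex spanned by the symbols $[g_1|\dotsb|g_q]$ with $g_ag_{a+1}\dotsm g_b\in U$ for all $a\le b$.
If $U$ is a subgroup, this is its bar complex.
The \textit{length} of a chain is the number of symbols which occur in it.
Below, $U$, $U'$ and $U''$ are neighborhoods of $1$.

\begin{lemma}\label{lem:uniform}
Let $1\le i\le d(G)$ and $N\ge1$.
There is an integer $N'$ with the following property.
For every $U$ there is $U'\subset U$ such that each cycle of length at most $N$ in $C_i(U')$ bounds a chain of length at most $N'$ in $C_{i+1}(U)$.
\end{lemma}
\begin{proof}
As $\Lambda$ is finite, a sequence of chains of bounded length in a group defines a chain in the ultrapower of the group, and every chain of the ultrapower arises in this way.
An equation $\partial w=z$ depends only on the coefficients and on which of finitely many symbols coincide.
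So it holds in the ultrapower if and only if it holds for $\omega$-almost all indices.

We first claim that, for some $N'$, every $i$-cycle of $G(\m)$ of length at most $N$ bounds a chain of length at most $N'$.
Otherwise, choose such cycles $z_j$ bounding no chain of length at most $j$.
They define a cycle of $G(\m)^\omega=G(\m^\omega)$.
The ring $V^\omega\supset k^\omega$ again satisfies the hypotheses of Theorem \ref{main3}; note that every element of $\m$ is a product of two elements of $\m$.
Hence this cycle bounds a chain of some length $L$.
Then almost all $z_j$ bound chains of length at most $L$, a contradiction.

Suppose that this $N'$ fails for some $U$.
Let $U_j\subset U$ be a decreasing basis of neighborhoods of $1$.
Choose cycles $z_j\in C_i(U_j)$ of length at most $N$ which bound no chain of length at most $N'$ in $C_{i+1}(U)$.
They define a cycle of $G(\m)$, which bounds a chain of length at most $N'$.
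Representatives of that chain lie in $C_{i+1}(U)$ and have boundary $z_j$ for almost all $j$, a contradiction.
\end{proof}

We remove the bound on the length by the method of acyclic models, as in Suslin's construction of universal homotopies \cite{Su84}.

\begin{theorem}\label{thm:proacyclic}
For every $U$ there is $U'\subset U$ such that $H_i(C_*(U'))\to H_i(C_*(U))$ is zero for $1\le i\le d(G)$.
\end{theorem}
\begin{proof}
We prove the following by induction on $0\le i\le d(G)$.
There is an integer $N_i$ such that, for every $U$, there are $U'\subset U$ and linear maps
\[
	h_q\colon C_q(U')\to C_{q+1}(U),\qquad0\le q\le i,
\]
which send symbols to chains of length at most $N_i$, with $h_0=0$ and with $\partial h_q+h_{q-1}\partial$ equal to the inclusion for $1\le q\le i$.

For $i=0$ take $N_0=0$.
Let $i\ge1$, and let $N'$ be given by Lemma \ref{lem:uniform} for $N=1+(i+1)N_{i-1}$.
Put $N_i=\max(N_{i-1},N')$.
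Given $U$, let $U''\subset U$ be the neighborhood provided by that lemma.
Apply the induction hypothesis to $U''$, obtaining $U'\subset U''$ and $h_0,\dotsc,h_{i-1}$.
For a symbol $x\in C_i(U')$, the chain $x-h_{i-1}\partial x$ is a cycle in $C_i(U'')$ of length at most $N$; for $i=1$, note that $\partial x=0$.
Let $h_i(x)\in C_{i+1}(U)$ be a chain of length at most $N'$ with this boundary.
This completes the induction.
\end{proof}

\subsection{The $p$-adic case}

\begin{proof}[Proof of Theorem \ref{main}]
Call a profinite group \textit{pro $d$-acyclic} if the pro system $\{H_i(U;\bb{F}_\ell)\}_U$, indexed by its open subgroups, is zero for all primes $\ell$ and all $1\le i\le d$.
A group has this property if and only if some open subgroup has it.

The property passes to extensions.
Indeed, let $N$ be a closed normal subgroup of a profinite group $\Pi$, with $N$ and $\Pi/N$ pro $d$-acyclic.
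For open subgroups $U\subset\Pi$, we have the spectral sequences
\[
	E^2_{s,t}=H_s(UN/N;H_t(U\cap N))\Rightarrow H_{s+t}(U).
\]
As $U$ shrinks, $E^2_{s,t}$ is pro zero for $1\le t\le d$ by the hypothesis on $N$, and for $t=0$, $1\le s\le d$ by the hypothesis on $\Pi/N$.

The group $\bb{Z}_p$ is pro $d$-acyclic, since $H_i(p^m\bb{Z}_p)=\bigwedge^i(p^m\bb{Z}_p\otimes\bb{F}_\ell)$.
Compact open subgroups of $G_j(k_j)$ are pro $d$-acyclic by Theorem \ref{thm:proacyclic}.
Now let $N$ be the kernel of the adjoint action of $\Gamma$ on $\bigoplus_j\Lie G_j$.
Its Lie algebra is the radical of $\Lie\Gamma$, so $N$ is an iterated extension of finite groups and copies of $\bb{Z}_p$.
The group $\Gamma/N$ has the same Lie algebra as $\prod_jG_j(k_j)$, so the two have isomorphic compact open subgroups.
Therefore $\Gamma$ is pro $d$-acyclic.

Small open subgroups of $\Gamma$ act trivially on $M$.
By duality and induction on the order of $M$, we get $\varinjlim_UH^t(U^\delta;M)=0$ for $1\le t\le d$.
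The colimit of the Hochschild--Serre spectral sequences of the open normal subgroups $U\subset\Gamma$ is
\[
	E_2^{s,t}=H^s_\cont\bigl(\Gamma;\varinjlim_UH^t(U^\delta;M)\bigr)\Rightarrow H^{s+t}(\Gamma^\delta;M),
\]
cf.\ \cite[I.2.2]{Se97}.
Its rows $1\le t\le d$ vanish, and its edge map is \eqref{eq:mislin}.
The theorem follows.
\end{proof}

\subsection{The archimedean case}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\bar{\mathrm{B}}\Gamma$ be the homotopy fiber of $\mathrm{B}\Gamma^\delta\to\mathrm{B}\Gamma$, that is, the homotopy quotient of the space $\Gamma$ by $\Gamma^\delta$.
It is connected.
By the Serre spectral sequence, it is enough to show that $H_i(\bar{\mathrm{B}}\Gamma)=0$ for $1\le i\le d(G)$.
The weak homotopy type of $\bar{\mathrm{B}}\Gamma$ depends only on the Lie algebra \cite{Mi83}, so we may assume that $\Gamma=G(k)$.

We use Suslin's model of this space \cite[\S4]{Su84}.
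Give $\Gamma$ a left invariant Riemannian metric, and let $U_\epsilon$ be the open ball of radius $\epsilon$ about $1$.
Let $Y_\epsilon$ be the simplicial set of tuples $(g_0,\dotsc,g_q)$ with $\bigcap_ag_aU_\epsilon\ne\emptyset$.
The group $\Gamma^\delta$ acts freely on it.
For small $\epsilon$ the balls are strongly convex, and the \v{C}ech space of the covering $\{gU_\epsilon\}_g$ maps to $Y_\epsilon$ and to $\Gamma$ by $\Gamma^\delta$-equivariant weak equivalences.
These maps are compatible with decreasing $\epsilon$.
Hence $X_\epsilon=\Gamma^\delta\backslash Y_\epsilon$ is a model of $\bar{\mathrm{B}}\Gamma$, and $X_{\epsilon'}\to X_\epsilon$ is a weak equivalence for $\epsilon'<\epsilon$.

Inside the bar complex of $\Gamma$, we have
\[
	C_*(X_{\epsilon'})\subset C_*(U_{2\epsilon'})\subset C_*(U_\epsilon)\subset C_*(X_\epsilon)\qquad\text{for }2\epsilon'\le\epsilon.
\]
The composite is a quasi-isomorphism.
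By Theorem \ref{thm:proacyclic}, the middle inclusion is zero on $H_i$ for $1\le i\le d(G)$, once $\epsilon'$ is small enough.
So $H_i(\bar{\mathrm{B}}\Gamma)=0$ in these degrees.
\end{proof}

\end{document}
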